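\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=1in,right=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\fS}{\mathfrak{S}}

\title[Stably rational pencils on cubic threefolds]{Cubic threefolds with a stably rational pencil of hyperplane sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the smooth complex cubic threefolds carrying a pencil of hyperplane sections whose generic member is smooth and stably rational over $\bC(t)$. They form two explicit families. One consists of fibrations in the surfaces of Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer, which had been reported not to occur on smooth cubic threefolds. The Fermat cubic belongs to neither family.
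\end{abstract}
\maketitle

\section{Introduction}
A smooth cubic threefold $X\subset\bP^4$ over $\bC$ is never rational \cite{CG}, but it is not known which ones are stably rational. Voisin showed that many of them have a decomposition of the diagonal \cite{Voisin}, and Engel, de Gaay Fortman and Schreieder showed that the very general one does not \cite{EGS}. The first stably rational examples are due to Tschinkel and Zhang \cite{TZ}. They choose a plane $\Pi\subset\bP^4$ and consider the generic fibre $S$ of the projection $X\dashrightarrow\bP^1$ from $\Pi$. If the cubic surface $S$ is stably rational over $\bC(t)$, then $X$ is stably rational. We call the pencil of hyperplanes through $\Pi$ a \textbf{stably rational pencil} if $S$ is smooth and stably rational.

Tschinkel and Zhang raise the question of whether stably rational cubic threefolds are dense in moduli, and note that they could not obtain this from their constructions \cite[Section 5]{TZ}. This leaves the problem of determining which cubics have a stably rational pencil. We solve it completely.

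\begin{theorem}\label{thm:main}
A smooth complex cubic threefold has a stably rational pencil if and only if, in suitable coordinates $x_1,x_2,x_3,y_0,y_1$, it is given by one of the equations
\begin{align}
9x_1x_2x_3&=ms(s-m)+f,\qquad s=x_1+x_2+x_3,\tag{A}\label{eq:A}\\
l_1x_1^2+x_1x_2x_3+l_2x_2^2&=x_3^3-3l_1l_2x_3+f.\tag{B}\label{eq:B}
\end{align}
Here $m,l_1,l_2$ are linear forms and $f$ is a cubic form in $y_0,y_1$.
\end{theorem}

Stably rational minimal quartic del Pezzo surfaces come in four types $I_0,\dots,I_3$, according to the Galois action on their lines. The threefolds of \cite{TZ} come from types $I_1$ and $I_3$, and lie in family \eqref{eq:B}. Family \eqref{eq:A} has type $I_0$, the type of the first stably rational irrational varieties \cite{BCSS}. It is reported in \cite[Section 1]{TZ}, on the basis of unpublished notes, that type $I_0$ cannot arise from a smooth cubic threefold. Family \eqref{eq:A} contradicts that assertion as it is stated there. We have not seen the notes, which may impose further hypotheses.

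Equation \eqref{eq:A} makes sense in any dimension, and a theorem of Shepherd-Barron \cite{SB} then gives:

\begin{proposition}[Proposition \ref{prop:A}]\label{prop:intro}
For every $n\ge3$ the cubic $n$-fold
\[
X=V\bigl(9x_1x_2x_3-y_0s(s-y_0)-y_1^3-\dots-y_{n-2}^3\bigr),\qquad s=x_1+x_2+x_3,
\]
is smooth, and $X\times\bP^2$ is rational over $\bQ$.
\end{proposition}

For $n=3$ the factor $\bP^2$ cannot be replaced by $\bP^1$, by a theorem of Gong and Xu \cite[Theorem 1.1]{GX}. The bound given in \cite[Section 4]{TZ} for types $I_1$ and $I_3$ is $\bP^{11}$.

The classification also shows where the method of pencils ends.

\begin{corollary}\label{cor:intro}
The cubic threefolds with a stably rational pencil lie in a subvariety of dimension at most $3$ of the $10$-dimensional moduli space. The Fermat cubic threefold has no stably rational pencil.
\end{corollary}

\begin{remark}
We do not settle the density question itself, and we were unable to decide whether the Fermat cubic threefold is stably rational. Corollary \ref{cor:intro} says only that a positive answer to either question needs a different construction.
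\end{remark}

\subsection*{Method of proof}
Results on del Pezzo surfaces from \cite{KST,TY,TZ} force the base plane of a stably rational pencil to contain a line $\ell\subset X$. Projection from $\ell$ gives a conic bundle over $\bP^2$, and the pencil becomes the pencil of lines through a point $o$. Stable rationality then means that some component $D$ of the discriminant quintic has degree three over the pencil, and that the double cover of $D$ is given by the discriminant of this triple cover. On the other hand, the double cover is branched exactly at the nodes of the quintic. Comparing the two descriptions of the branch points determines the quintic, with one answer when $D$ is a quartic and another when it is a cubic. We recover $X$ by the Torelli theorem.

\subsection*{Outline}
Section \ref{sec:prelim} collects facts about conic bundles and cubic surfaces. In Section \ref{sec:families} we show that both families carry stably rational pencils. In Section \ref{sec:class} we prove Theorem \ref{thm:main} and Corollary \ref{cor:intro}.

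\section{Preliminaries}\label{sec:prelim}
We work over $\bC$ unless another field is specified. Section \ref{subsec:conic} concerns the conic bundle attached to a line, Section \ref{subsec:triple} concerns triple covers, and Section \ref{subsec:criterion} gives the criterion for stable rationality.

\subsection{Conic bundles}\label{subsec:conic}
Let $X$ be a smooth cubic threefold and $\ell\subset X$ any line. Projection from $\ell$ defines a conic bundle $\mathrm{Bl}_\ell X\to\bP^2$. Its discriminant $\Delta$ is a plane quintic, and the components of the singular fibres define a double cover $\widetilde\Delta\to\Delta$.

\begin{theorem}[{\cite[Chapters I and II]{Beauville}}]\label{thm:beauville}
The curve $\Delta$ has at worst nodes. The induced double cover of its normalisation is branched exactly at the preimages of the nodes, and $\widetilde\Delta$ is obtained by gluing the corresponding ramification points. The intermediate Jacobian of $X$ is the Prym variety of $\widetilde\Delta\to\Delta$, as a principally polarised abelian variety.
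\end{theorem}

A smooth cubic threefold is determined by its polarised intermediate Jacobian \cite{CG}, and a double cover of $\bP^1$ is determined by its branch points. Hence:

\begin{lemma}\label{lem:torelli}
The cubic $X$ is determined up to isomorphism by $\Delta$ and the double covers of the normalisations of its non-rational components.
\end{lemma}

Suppose that $\ell$ lies in the plane $\Pi$, and let $o\in\bP^2$ be the image of $\Pi$. Put $K=\bC(t)$. Projection from $\ell$ makes the generic member $S$ of the pencil a conic bundle over the generic line $\bP^1_K$ through $o$, with discriminant $\Delta\cap\bP^1_K$. If $S$ is smooth, it has five distinct geometric singular fibres, so $o$ is not a node of $\Delta$.

The surface $S$ is smooth whenever the curve $X\cap\Pi$ is reduced. Indeed, a general member of the pencil is smooth off $\Pi$ by Bertini's theorem and is smooth at the smooth points of $X\cap\Pi$. Each of the finitely many remaining points is singular on at most one member.

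\subsection{Triple covers}\label{subsec:triple}
Let $\varphi\colon D\to\bP^1$ be a morphism of degree three from a smooth connected projective curve, with discriminant $\delta_\varphi\in K^*/K^{*2}$. We call $z\in D$ \textbf{co-critical} if the fibre through $z$ is $z+2z'$ with $z'\ne z$.

\begin{lemma}\label{lem:cocritical}
The extension $\bC(D)(\sqrt{\delta_\varphi})$ is branched exactly at the co-critical points.
\end{lemma}
\begin{proof}
The discriminant has odd order exactly below the fibres of the form $z+2z'$. Its pullback has odd order at $z$ and even order at $z'$.
\end{proof}

Now let $D=V(F)$ be a smooth plane cubic and let $\varphi$ be the projection from $o\notin D$. Write $F(\cdot,\cdot,\cdot)$ for the polarisation of $F$. The classical \textbf{satellite conic} of $o$ is
\begin{equation}\label{eq:satellite}
4F(o)F(o,z,z)-3F(o,o,z)^2=0.
\end{equation}
In coordinates with $o=(1:0:0)$ and $F=\tau^3+p(y_0,y_1)\tau+f(y_0,y_1)$, it is the conic $3\tau^2+4p=0$. It contains every co-critical point, since $(\tau-r)^2(\tau+2r)$ has $p=-3r^2$ and simple root $-2r$.

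\subsection{Stably rational cubic surfaces}\label{subsec:criterion}
Let $S$ be a smooth cubic surface over a field $K$ of characteristic zero, containing a $K$-line $\ell$. Contracting $\ell$ gives a quartic del Pezzo surface $S'$ with a $K$-point. The Galois group acts on the ten components of the five singular fibres of $S\to\bP^1_K$ through the group $W(D_5)$ of signed permutations with an even number of sign changes. Let $c_i$ exchange the components of the $i$th fibre, and put
\[
\Gamma=\langle c_1c_2c_3c_5(2,5),\ c_3c_4(3,4)(1,5,2)\rangle.
\]
This is the group of type $I_3$, and it has order $24$.

\begin{theorem}[{\cite{KST}, \cite[Proposition 4.1, Lemma 4.2 and its proof, Corollary 4.3]{TZ}}]\label{thm:TZ}
If the Galois image is conjugate to a subgroup of $\Gamma$, then $S'$ is stably $K$-rational. If $S'$ is $K$-minimal and stably $K$-rational, then the Galois image is conjugate to a subgroup of $\Gamma$ of order divisible by three.
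\end{theorem}

\begin{theorem}[{\cite{TY}}]\label{thm:TY}
A $K$-minimal smooth cubic surface is not stably $K$-rational.
\end{theorem}

We will use the following condition on $(S,\ell)$:
\begin{itemize}
\item[$(*)$] There is a singular fibre over a closed point of $\bP^1_K$ with cubic residue field $K'$, and its two components are indexed by the quadratic algebra $K'[\sqrt{\operatorname{disc}(K'/K)}]$.
\end{itemize}

\begin{lemma}\label{lem:star}
Condition $(*)$ holds if and only if the Galois image is conjugate to a subgroup of $\Gamma$ of order divisible by three.
\end{lemma}
\begin{proof}
Consider the elements of $W(D_5)$ that preserve $\{1,2,5\}$ and act on the six components $\{1,2,5\}\times\{\pm\}$ by $(g,\operatorname{sgn}g)$ for some $g\in\fS_3$. They form a group of order $6\cdot4$ containing both generators of $\Gamma$, so this group is $\Gamma$. Condition $(*)$ says that, for some labelling of the components, the Galois image lies in $\Gamma$ and is transitive on $\{1,2,5\}$. Since $c_3$ normalises $\Gamma$, the relabelling can be taken in $W(D_5)$.
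\end{proof}

Finally, we need the original example of type $I_0$, with Shepherd-Barron's improvement from $\bP^3$ to $\bP^2$.

\begin{theorem}[{\cite{BCSS,SB}}]\label{thm:BCSS}
Let $R\in K[x]$ be an irreducible cubic polynomial whose discriminant is, up to a square, the non-square $\varepsilon$. Let $V$ be the surface $u^2-\varepsilon v^2=R(x)$. Then $V\times\bP^2$ is $K$-rational.
\end{theorem}

\section{The two families}\label{sec:families}
For both families we take $\Pi=V(y_0,y_1)$ and $\ell=V(x_3,y_0,y_1)$. The curve $X\cap\Pi$ is a triangle in case \eqref{eq:A}, and the union of a line and a smooth conic in case \eqref{eq:B}. Thus $S$ is smooth whenever $X$ is.

\subsection{The family \eqref{eq:A}}
In this subsection $k$ is any field of characteristic zero and $n\ge3$. Let $m\ne0$ be a linear form and $f$ a cubic form in $y=(y_0,\dots,y_{n-2})$. Let $X_{m,f}\subset\bP^{n+1}_k$ be defined by \eqref{eq:A}. We call a form nonsingular if its differential vanishes only at the origin.

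\begin{proposition}\label{prop:A}
Assume that $3f-m^3$, $4f-m^3$ and $f|_{m=0}$ are nonsingular. Then $X_{m,f}$ is smooth and $X_{m,f}\times\bP^2$ is $k$-rational.
\end{proposition}
\begin{proof}
At a singular point of the affine cone we have
\[
9x_1x_2=9x_1x_3=9x_2x_3=m(2s-m),\qquad df+s(s-2m)\,dm=0.
\]
If $m(2s-m)\ne0$, then $x_1=x_2=x_3=s/3$, so $s=m$ and $d(3f-m^3)=0$. If $m=2s\neq0$, then $d(4f-m^3)=0$. In both cases $y=0$, contradicting $m\ne0$. If $m=0$, then $df=-s^2dm$. This gives $y=0$ and then $s=0$. Two of the $x_i$ vanish, so all three do. Hence $X_{m,f}$ is smooth.

Put $K=k(\bP^{n-2})$ and dehomogenise $y$, so that $m,f\in K$. The generic fibre $S$ of the projection to $\bP^{n-2}$ has affine equation \eqref{eq:A}. In the coordinates $\tau=x_3$, $s$ and $d=x_1-x_2$, it reads
\begin{equation}\label{eq:conic}
(9\tau-4m)s^2+(4m^2-18\tau^2)s+9\tau^3-4f=9\tau d^2.
\end{equation}
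Completing the square in $s$ gives $z^2-9\tau(9\tau-4m)d^2=4P$, where
\begin{equation}\label{eq:P}
P=9(m\tau^3-m^2\tau^2+f\tau)+m^4-4mf.
\end{equation}
Substitute $\tau=m(T+1)/3$ and set
\[
c=3f/m^3-1,\quad \varepsilon=-3(4c+1),\quad p=T^3+c(3T-1),\quad A=3(T+1)(3T-1).
\]
Then $P=m^4p/3$ and $9\tau(9\tau-4m)=m^2A$. So the conic \eqref{eq:conic} has class $(A,3p)$ in $\operatorname{Br}K(T)$. The identities
\begin{align*}
A&=9(T+1)^2-4\cdot3(T+1),\\
\varepsilon A&=9(T+1)^2(2T-1)^2-36(T+1)p
\end{align*}
show that $(A,3(T+1))=0$ and $(\varepsilon A,(T+1)p)=0$. Therefore
\begin{equation}\label{eq:brauer}
(A,3p)=(A,(T+1)p)=(\varepsilon,(T+1)p).
\end{equation}
With $x=1/(T+1)$ and $R(x)=x^3p(1/x-1)$, it follows that $S$ is $K$-birational to the surface $u^2-\varepsilon v^2=R(x)$.

The function $c$ has a simple zero along $3f=m^3$, so $p$ is irreducible by Eisenstein's criterion. The discriminant of $p$ is $-27c^2(4c+1)=9c^2\varepsilon$, and $\varepsilon$ is not a square because it has a simple zero along $4f=m^3$. The cubic $R$ defines the same field as $p$. By Theorem \ref{thm:BCSS}, $S\times\bP^2$ is $K$-rational. As $K/k$ is purely transcendental, $X_{m,f}\times\bP^2$ is $k$-rational.
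\end{proof}

Proposition \ref{prop:intro} is the case $m=y_0$ and $f=y_1^3+\dots+y_{n-2}^3$.

\begin{lemma}\label{lem:A}
Every smooth threefold $X$ of the form \eqref{eq:A} has a stably rational pencil. The discriminant of $(X,\ell)$ is $V(\tau P)$, and the double cover of the quartic $V(P)$ is given by $\sqrt{m^4-4mf}$.
\end{lemma}
\begin{proof}
We check that the hypotheses of Proposition \ref{prop:A} are necessary for smoothness. If $m$ is the zero form, then $(1:0:0:0:0)$ is singular. If $y\neq0$ is a critical point of $3f-m^3$, then $(m/3,m/3,m/3,y)$ is singular. If it is a critical point of $4f-m^3$, then $(m/2,0,0,y)$ is singular. If it is a critical point of $f|_{m=0}$, then $df=-s^2dm$ for some $s$, and $(s,0,0,y)$ is singular.

So the proof of Proposition \ref{prop:A} applies, and $S$ is stably rational. The determinant of \eqref{eq:conic} is a constant multiple of $\tau P$. By \eqref{eq:brauer}, the residue of the conic along $V(P)$ is $\varepsilon=9(m^4-4mf)/m^4$.
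\end{proof}

\subsection{The family \eqref{eq:B}}
Write $\tau=x_3$, and let
\[
D=V(\tau^3-3l_1l_2\tau+f),\qquad Q=V(\tau^2-4l_1l_2).
\]
The discriminant of \eqref{eq:B} with respect to $\ell$ is $D\cup Q$, and $Q$ is the satellite conic of $o=(1:0:0)$.

\begin{lemma}\label{lem:B}
If $D$ is smooth and $D\cup Q$ has only nodes, then the threefold \eqref{eq:B} is smooth. Every smooth threefold of the form \eqref{eq:B} has a stably rational pencil, and the double cover of $D$ is given by the discriminant of the projection from $o$.
\end{lemma}
\begin{proof}
Consider a singular point $(x_1,x_2,z)$, where $z=(\tau,y_0,y_1)$. If $x_1=x_2=0$, then $D$ is singular at $z$. If $z=0$, then $x_1x_2=0$ and $x_1^2l_1+x_2^2l_2$ is the zero form. Thus $l_1l_2=0$ and $Q$ is a double line.

In the remaining case, $(x_1,x_2)$ lies in the kernel of the binary quadratic form on the left of \eqref{eq:B}, so $z\in Q\cap D$. The differential of the equation of $D$ at $z$ equals $x_1^2dl_1+x_1x_2d\tau+x_2^2dl_2$. This defines the tangent line of $Q$ if $Q$ is smooth at $z$. So $D\cup Q$ does not have a node at $z$. This proves the first assertion.

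Now suppose that \eqref{eq:B} is smooth. Then $D$ is smooth, hence irreducible. Its double cover is given by $\sqrt{\tau^2-4l_1l_2}$. If $\theta$ is a root of $\tau^3+p\tau+f$, the discriminant of this polynomial is $-(3\theta^2+p)^2(3\theta^2+4p)$. For $p=-3l_1l_2$ this is $\theta^2-4l_1l_2$ up to a square. Thus $(*)$ holds, and $S$ is stably rational by Lemma \ref{lem:star} and Theorem \ref{thm:TZ}.
\end{proof}

\section{The classification}\label{sec:class}
Let $X$ be a smooth cubic threefold with a stably rational pencil. Let $\Pi$ be its base plane and $S$ its generic member, a surface over $K=\bC(t)$.

\begin{lemma}\label{lem:line}
There is a line $\ell\subset X\cap\Pi$ such that $(S,\ell)$ satisfies $(*)$.
\end{lemma}
\begin{proof}
The surface $S$ has a $K$-point by Tsen's theorem. It is not $K$-rational, since $X$ is irrational. By Theorem \ref{thm:TY} it is not minimal. Del Pezzo surfaces of degree at least five with a rational point are rational \cite{Manin}. So $S$ contains a $K$-line whose contraction is a minimal quartic del Pezzo surface, and $(*)$ follows from Theorem \ref{thm:TZ} and Lemma \ref{lem:star}.

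The $K$-line defines a morphism from $\bP^1$ to the Fano surface of $X$. This morphism is constant, because the Albanese map of the Fano surface is an immersion \cite{CG}. Hence the line lies in every member of the pencil.
\end{proof}

Let $\Delta$ and $o$ be as in Section \ref{subsec:conic}. By $(*)$, the quintic $\Delta$ has an irreducible component $D$ such that projection from $o$ induces a map $\varphi\colon D^\nu\to\bP^1$ of degree three on the normalisation. The double cover of $D^\nu$ is given by $\sqrt{\delta_\varphi}$. Theorem \ref{thm:beauville} and Lemma \ref{lem:cocritical} give
\begin{equation}\label{eq:key}
\{\text{co-critical points of }\varphi\}=\{\text{points of }D^\nu\text{ above nodes of }\Delta\}.
\end{equation}
Since $o$ is not a node of $\Delta$, either $D$ is a quartic through $o$ or $D$ is a cubic not through $o$.

\begin{proposition}\label{prop:quartic}
If $D$ is a quartic, then $X$ has the form \eqref{eq:A}.
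\end{proposition}
\begin{proof}
Here $\Delta=D\cup L$, where $L$ is a line not through $o$. Choose coordinates $(\tau:y_0:y_1)$ with $o=(1:0:0)$ and $L=V(\tau)$. The equation of $D$ is
\begin{equation}\label{eq:D}
9(\alpha\tau^3+\beta\tau^2+\gamma\tau)+\delta=0,
\end{equation}
where $\alpha,\beta,\gamma,\delta$ are binary forms of degrees $1,2,3,4$. We have $\alpha\ne0$ because $D$ is smooth at $o$. The form $\delta$ has four distinct roots because $D$ meets $L$ transversally.

The double cover of $L$ is given by $\sqrt\delta$. The singular fibre of $S$ over $o$ is split, since it is defined over $\bC$. An element of the Galois group makes an odd number of sign changes on the three fibres coming from $D$ exactly when it moves $\sqrt{\delta_\varphi}$. Its total number of sign changes is even, so $\delta_\varphi=\delta$ modulo squares. Thus $\varphi$ has exactly four co-critical points. By \eqref{eq:key} they are the points of $D\cap L$, and $D$ is smooth.

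View \eqref{eq:D} as a family of binary cubics, allowing the root $\tau=\infty$. At each root of $\delta$, the two roots other than $\tau=0$ coincide. So the quartic form $\beta^2-4\alpha\gamma$ vanishes there, and
\[
\beta^2-4\alpha\gamma=\rho\delta\qquad\text{for some }\rho\in\bC.
\]

Since $D$ has genus three, the ramification divisor of $\varphi$ has degree ten. There are four simple ramification points, so $\varphi$ is totally ramified over three points $t_1,t_2,t_3$, none of which is a root of $\delta$. Over each $t_i$ the cubic \eqref{eq:D} is a cube $(b\tau+e)^3$ with $e\ne0$. There we have
\begin{equation}\label{eq:cube}
\alpha=\frac{b^3}{9},\qquad\beta=\frac{b^2e}{3},\qquad\gamma=\frac{be^2}{3},\qquad \rho e=-\frac{b^4}{27}.
\end{equation}
If $\rho=0$, then the nonzero linear form $\alpha$ vanishes at all three $t_i$, which is impossible. So $\rho\ne0$, and multiplying \eqref{eq:D} by a constant makes $\rho=1$.

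Now \eqref{eq:cube} gives $\beta=-\alpha^2$ and $3\gamma=\alpha^3$ at each $t_i$. The first is an equality of quadratic forms at three points, so it holds identically. With $m=\alpha$ and $f=\gamma$ we obtain $\delta=m^4-4mf$. Thus \eqref{eq:D} is the polynomial $P$ of \eqref{eq:P}.

Since $\delta$ has distinct roots, $4f-m^3$ and $f|_{m=0}$ are nonsingular, and $3f-m^3\ne0$. The last form has the three distinct roots $t_i$, so it is nonsingular too. Hence $X_{m,f}$ is smooth by Proposition \ref{prop:A}. By Lemma \ref{lem:A} it has the same discriminant as $X$, and the same double cover of $D$. Lemma \ref{lem:torelli} gives $X\cong X_{m,f}$.
\end{proof}

\begin{proposition}\label{prop:cubic}
If $D$ is a cubic, then $X$ has the form \eqref{eq:B}.
\end{proposition}
\begin{proof}
Here $\Delta=D\cup Q$, where $Q$ is a reduced conic meeting $D$ in six distinct points. By \eqref{eq:key} these points are co-critical. A triple cover of $\bP^1$ by a rational curve has at most four co-critical points, so $D$ is smooth. Write $D=V(\tau^3+p\tau+f)$ with $o=(1:0:0)$.

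The conic $Q$ and the satellite conic $V(3\tau^2+4p)$ cut out the same divisor on $D$. They coincide, since $D$ lies on no conic. Factor $p=-3l_1l_2$. By Lemma \ref{lem:B}, the threefold \eqref{eq:B} with these forms is smooth, with the same discriminant as $X$ and the same double cover of $D$. It is isomorphic to $X$ by Lemma \ref{lem:torelli}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The condition is sufficient by Lemmas \ref{lem:A} and \ref{lem:B}. It is necessary by Propositions \ref{prop:quartic} and \ref{prop:cubic}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
The pairs $(m,f)$ form a $6$-dimensional space with an action of $\mathrm{GL}_2$. The triples $(l_1,l_2,f)$ form an $8$-dimensional space with an action of $\mathrm{GL}_2\times\mathbb G_m$, where $\mathbb G_m$ rescales $x_1$ and $x_2$ by inverse factors. The generic stabilisers are finite. So the two families have at most $2$ and $3$ moduli respectively.

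Let $X$ be the Fermat cubic, whose automorphism group is $(\mu_3^5\rtimes\fS_5)/\mu_3$. Let $\omega$ be a primitive cube root of unity.

First we exclude \eqref{eq:A}. The substitution $x_i=l+\omega^ix+\omega^{-i}z$ diagonalises the cyclic permutation of the $x_i$ and turns \eqref{eq:A} into
\[
x^3+z^3-3lxz=g,\qquad -27g=(3l-m)^3+m^3-3f.
\]
The curves $V(g)$ and $V(g+l^3)$ in the fixed plane depend only on this automorphism of order three. They are distinct, and the second contains the point $y=0$, whose polar conic with respect to $g$ is a double line.

An automorphism of $X$ with eigenvalues $(1,1,1,\omega,\omega^2)$ is diagonal or conjugate to a $3$-cycle. In the first case $l=0$, and the two curves coincide. In the second case, suitable coordinates give
\[
l=-2w_0,\qquad -g=w_0^3+w_1^3+w_2^3,\qquad -(g+l^3)=9w_0^3+w_1^3+w_2^3.
\]
The points whose polar conic is a double line are the three coordinate points, and none lies on $V(g+l^3)$.

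Next we exclude \eqref{eq:B}. That cubic has the involution changing the signs of $x_1$ and $x_2$, which determines the curves $D$ and $Q$. An involution of $X$ with eigenspaces of dimensions $2$ and $3$ is conjugate to $(12)(34)$. For it we find, after rescaling coordinates,
\[
D=V(F),\quad F=w_0^3+w_1^3+w_2^3,\qquad Q=V(w_0w_1).
\]
By \eqref{eq:satellite}, there would be a point $o=(o_0:o_1:o_2)$ such that
\[
4F(o)\sum_io_iw_i^2-3\Bigl(\sum_io_i^2w_i\Bigr)^2
\]
is a nonzero multiple of $w_0w_1$. The mixed terms give $o_0o_1\neq0$ and $o_2=0$. The square terms then give $4(o_0^3+o_1^3)=3o_0^3=3o_1^3$, which is impossible.
\end{proof}

\begin{thebibliography}{BCSS85}

\bibitem[Bea77]{Beauville}
A.~Beauville, \emph{Vari\'et\'es de Prym et jacobiennes interm\'ediaires}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 309--391.

\bibitem[BCSS85]{BCSS}
A.~Beauville, J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc and P.~Swinnerton-Dyer, \emph{Vari\'et\'es stablement rationnelles non rationnelles}, Ann. of Math. (2) \textbf{121} (1985), 283--318.

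\bibitem[CG72]{CG}
C.~H.~Clemens and P.~A.~Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. (2) \textbf{95} (1972), 281--356.

\bibitem[EGS25]{EGS}
P.~Engel, O.~de Gaay Fortman and S.~Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[GX26]{GX}
T.~Gong and S.~Xu, \emph{Irrationality of the first stabilization of a complex smooth cubic threefold}, arXiv:2609.21642.

\bibitem[KST89]{KST}
B.~\`E.~Kunyavski\u{\i}, A.~N.~Skorobogatov and M.~A.~Tsfasman, \emph{Del Pezzo surfaces of degree four}, M\'em. Soc. Math. France \textbf{37} (1989).

\bibitem[Man86]{Manin}
Yu.~I.~Manin, \emph{Cubic forms}, second edition, North-Holland, 1986.

\bibitem[SB04]{SB}
N.~I.~Shepherd-Barron, \emph{Stably rational irrational varieties}, The Fano Conference, Univ. Torino, 2004, 693--700.

\bibitem[TY20]{TY}
Yu.~Tschinkel and K.~Yang, \emph{Potentially stably rational del Pezzo surfaces over nonclosed fields}, Combinatorial and Additive Number Theory III, Springer, 2020.

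\bibitem[TZ26]{TZ}
Yu.~Tschinkel and Z.~Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

\bibitem[Voi17]{Voisin}
C.~Voisin, \emph{On the universal $\mathrm{CH}_0$ group of cubic hypersurfaces}, J. Eur. Math. Soc. \textbf{19} (2017), 1619--1653.

\end{thebibliography}
\end{document}
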